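# External-Memory Hashing: Faster Updates and a Tight log log Barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

The best known external-memory hash tables, due to Iacono and Pătraşcu and to Conway, Farach-Colton and Shilane, answer queries in $O(\log_\lambda N)$ I/Os and perform updates in $O((\lambda+\log\log M+\log_{M/B}N)/B)$ I/Os. We address both overhead terms.

We prove a cell-probe lower bound showing that polylogarithmic query time requires update time $\Omega(\log\log N/B)$. This establishes the $\log\log$ case of a conjecture of Iacono and Pătraşcu. We also extend the data structure below this barrier. For polynomially large caches and every query time $\log N\le q\le N$, the optimal update time is $\Theta\big(\frac1B\log\frac{2\log N}{\log q}\big)$. Finally, using a recent integer-sorting algorithm, we reduce the term $\log_{M/B}N$ to $(\log_{M/B}N)^{1-\varepsilon}(\log_MN)^{\varepsilon}$ for any fixed $\varepsilon<1/2$.

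## 1. Introduction

We use the external-memory model [AV88]. Words have $w=\Theta(\log N)$ bits, blocks have $B$ words, and the cache has $M$ words. A dictionary receives at most $N$ updates (insertions, overwrites and deletions). Keys and values occupy $O(1)$ words. We write $t_u$ for the amortized number of I/Os per update. Logarithms are binary, and $[n]=\{0,\dots,n-1\}$.

### 1.1 Previous results

**Upper bounds.** Assuming $B\ge\log N$ and $M\ge B^{1+\Omega(1)}$, Iacono and Pătraşcu [IP12] obtained update time $O(\lambda/B)$ and query time $O(\log_\lambda N)$ for $\max\{\log\log N,\log_MN\}\le\lambda\le B$. The main theorem of Conway, Farach-Colton and Shilane [CFS18, Theorem 3] gives this query time with

$$t_u=O\!\left(\frac{\lambda+\log\log M+\log_{M/B}N}{B}\right).\tag{1}$$

For update time $O(\lambda/B)$ with $\lambda=o(\log\log N)$, the best stated bound I know of comes from buffer trees [Arg03; IP12, Theorem 1]. Given enough cache, they have query time $N^{\Theta(1/\lambda)}$.

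**Lower bounds.** Improving on [YZ10, VZ10], Iacono and Pătraşcu proved that $t_u=\lambda/B\le1-\Omega(1)$ forces query time $\Omega(\log_\lambda N)$, provided $B\ge\log N$ and $M\le N^{1-\Omega(1)}$. This bound never exceeds $\log N$, so it permits $O(1/B)$ updates with logarithmic queries.

They identified the range $1/B\le t_u\le\log\log N/B$ as the remaining gap. They conjectured that polylogarithmic queries are impossible when $Bt_u=o(\max\{\log\log N,\log_MN\})$. I know of no subsequent progress on this conjecture.

### 1.2 New results

Define

$$\sigma_\varepsilon=(\log_{M/B}N)^{1-\varepsilon}(\log_MN)^{\varepsilon}.$$

Then $\log_MN\le\sigma_\varepsilon\le\sigma_0=\log_{M/B}N$.

**Theorem 1 (upper bound).** Fix $0\le\varepsilon<1/2$ and an integer $c\ge1$. Suppose $B\ge\log N$ and $C_0B\le M\le N$, where $C_0$ is a sufficiently large constant. There are randomized, always-correct dictionaries with the following bounds.

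* **(a)** For $2\le\lambda\le B$: query time $O(\log_\lambda N)$ and
$$t_u=O\!\left(\frac{\lambda+\log\log M+\sigma_\varepsilon}{B}\right).$$
* **(b)** For $\log N\le q\le N$: query time $O(q)$ and
$$t_u=O\!\left(\frac1B\Big(\log\frac{2\log N}{\log q}+\sigma_\varepsilon\Big)\right).$$

The update bounds hold for every outcome of the coins. The query bounds hold in expectation for every update sequence. They hold with probability $1-O(N^{-c})$ when the updates insert distinct keys. The space is $O(N/B)$ blocks, plus polynomial scratch space for sorting when $\varepsilon>0$.

For $\varepsilon>0$, part (a) reduces the last term of (1) by a factor $(\log_{M/B}M)^\varepsilon$. For example, take $M=\Theta(B)$ and $N=B^{O(1)}$. Query time $O(\log N/\log\log N)$ then costs $O((\log N)^{0.51}/B)$ per update, compared with $O(\log N/B)$ in (1). Part (b) improves the buffer-tree update factor $\log_qN$ to its logarithm.

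The next theorem is the main technical contribution.

**Theorem 2 (lower bound).** Fix $0<\delta<1$, and let $M\le N^{1-\delta}$ and $q\ge2$. Consider any randomized cell-probe structure for insertions and membership queries over the universe $[4N]$. Suppose each query has expected cost at most $q$ and error probability at most $1/3$. Then the expected amortized insertion cost satisfies

$$t_u\ \ge\ \frac{c_1}{B}\left(\log\min\Big\{B,\frac{\log N}{\log q}\Big\}-c_2\right).$$

The constants $c_1,c_2>0$ depend only on $\delta$ and on the constants in $w=\Theta(\log N)$.

The theorem allows arbitrary encodings and adaptive access patterns. Since it allows constant error, it also applies to approximate-membership filters.

**Corollary 3.** Suppose $B\ge\log N$ and $C_0B\le M\le N^{1-\delta}$.

1. Polylogarithmic query time requires $t_u=\Omega(\log\log N/B)$. Thus the Iacono–Pătraşcu conjecture holds whenever $\log_MN=O(\log\log N)$.
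2. If $M/B\ge N^{\delta}$, then for every $\log N\le q\le N$ the optimal update time of an always-correct dictionary with expected query time $O(q)$ is
$$\Theta\!\left(\frac1B\log\frac{2\log N}{\log q}\right).$$

*Proof.* Item 1 is immediate from Theorem 2. In item 2 we have $\sigma_0=O(1)$, so Theorem 1(b) gives the upper bound. For the lower bound, combine Theorem 2 with $t_u=\Omega(1/B)$. The latter holds because $N$ arbitrary one-word values must be stored and $M=o(N)$. ∎

In the setting of item 2, the optimal query time for update time $\lambda/B$ with $1\ll\lambda\ll\log\log N$ is therefore $N^{2^{-\Theta(\lambda)}}$. This closes the gap identified in [IP12].

Only the case $\varepsilon>0$ of Theorem 1 uses the recent sorting algorithm of Li, Li and Liu [LLL26]. All other results, including Corollary 3, are independent of it.

## 2. The lower bound

We classify probes by when their cell is next probed, as in the information-transfer method of Pătraşcu and Demaine [PD06]. The new ingredient is an entropy potential that supports a second recursion, over the *levels* of the time tree.

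Here is the intuition. To keep queries fast while a key's age doubles $k$ times, the structure must re-read $\Omega(k)$ bits about the key. These bits may have been written *late*, during the preceding $k$ doublings. Otherwise they were written *early*, when the key belonged to a batch $2^k$ times smaller, and then they must also reveal $\Omega(k)$ bits about which batch that was. The potential has one term for each case. The resulting charges add up over the scales $k=k_0,2k_0,4k_0,\dots$, and each scale contributes $\Omega(\log N)$ bits per key.

### 2.1 Setup

Cells have $b=Bw$ bits and $w$-bit addresses. A probe reads a cell and then overwrites it, possibly with the same contents. Between operations, the algorithm retains a cache of $Mw$ bits. It has free access to the current time and to a string of random coins. Inserting a key that is already present is allowed.

By using a prefix of the insertions, we may assume that $N$ is a power of two and that the universe has size $U\ge4N$. This changes $t_u$ by a factor of at most two.

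Insert independent uniform keys $X_1,\dots,X_N\in[U]$. The expected total number of probes is at most $Nt_u$. All queries below are hypothetical and do not affect this run.

A *level-$a$ interval* is an aligned interval of $2^a$ insertion times. For an interval $\mu$, define:

* $X_\mu$, the sequence of keys inserted in $\mu$;
* $S_\mu$, the multiset of those keys;
* $P_\mu$, the *past*, consisting of the coins and all keys inserted before $\mu$;
* $r_\mu$, the number of probes made in $\mu$.

A *window* is a range of levels $W=(a,a+k]$ with $a+k\le\log N$. A probe is *$W$-marked* if the next probe to the same cell occurs in the same level-$(a+k)$ interval but in a different level-$a$ interval. Disjoint windows mark disjoint sets of probes. The union of two adjacent windows marks the union of their marked sets.

Let $Y^W_t$ be a list with one entry for each probe of insertion $t$. The entry is the $b$ bits written if the probe is $W$-marked, and $\bot$ otherwise. Put $Y^W_\mu=(Y^W_t)_{t\in\mu}$.

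The marks depend on the future. However, once $(P_\mu,X_\mu)$ is fixed, $Y^W_\mu$ has at most $2^{r_\mu}$ possible values. Hence

$$H(Y_\mu^W\mid P_\mu,X_\mu)\le\mathbb E\,r_\mu.\tag{2}$$

The potential of a window $W$ at level $i$ is

$$\Phi(W,i)=\sum_{\mu\text{ of level }i}\Big[H(Y^W_\mu\mid P_\mu)+H(Y^W_\mu\mid P_\mu,S_\mu)\Big].$$

Set $\gamma=1/576$.

**Proposition 4.** Suppose $t_u\le\gamma$. Let $W=(a,a+k]$ be a window with $1\le k\le a$ and $2^a\ge\max\{Mw,288\}$. Then

$$\Phi(W,a)-\Phi(W,a-k)\ \ge\ N\big(\gamma k-\log(q+2)-4-(w+4)t_u\big).$$

Sections 2.2–2.5 prove this proposition. In those sections we fix $W$, omit it from the notation, and put $K=2^k$. The letters $\beta\subset\mu\subset\nu$ denote nested intervals of levels $a-k$, $a$ and $a+k$.

### 2.2 A rectangle property

Let $A_\mu$ record the sequence of addresses probed by each insertion in $\mu$, together with the cache at the end of $\mu$. It has a prefix code using $w+1$ bits per probe, one bit per insertion, and $Mw\le|\mu|$ bits for the cache. Thus

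$$\sum_\mu H(A_\mu)\le2N+(w+1)Nt_u.\tag{3}$$

We use the following further notation.

* $C_\mu=(P_\mu,A_\mu,Y_\mu)$.
* $F_\mu$ is the sequence of keys inserted in $\nu$ after $\mu$.
* $\Lambda_\nu$ is the binary string indicating which probes in $\nu$ are marked.
* $\mathrm{Yes}_\nu$ is the set of $x\in[U]$ for which a query at the end of $\nu$ answers yes.
* $\mathrm{Hit}_\mu$ is the set of $x$ for which that query probes a cell whose most recent insertion probe was in $\mu$.

**Lemma 5.** Given $C_\mu$, the variables $X_\mu$ and $F_\mu$ are independent. Moreover, $(C_\mu,F_\mu)$ determines $\Lambda_\nu$, $\mathrm{Hit}_\mu$ and $\mathrm{Yes}_\nu\setminus\mathrm{Hit}_\mu$.

*Proof.* We use the cut-and-paste argument of communication complexity. Fix $P_\mu$. Suppose two values $(y,z)$ and $(y',z')$ of $(X_\mu,F_\mu)$ produce the same $(A_\mu,Y_\mu)$.

At the end of $\mu$, the two runs have the same cache. Their memories can differ only in cells whose last probe in $\mu$ is unmarked. The run $(y,z)$ does not probe any such cell again in $\nu$. By induction on probes, the runs $(y',z)$ and $(y,z)$ behave identically from the end of $\mu$ to the end of $\nu$.

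These two runs therefore have the same addresses throughout $\nu$, and hence the same marks. In particular, $(y',z)$ has the same marks in $\mu$ as $(y',z')$, so it produces the same $(A_\mu,Y_\mu)$. The inputs producing a given $(A_\mu,Y_\mu)$ thus form a product set. This proves independence.

At the end of $\nu$, the states of the runs $(y,z)$ and $(y',z)$ differ only in cells last probed in $\mu$. This set of cells is the same in both runs. A query behaves identically in the two states until it probes one of these cells. Together with the equality of marks, this proves the second claim. ∎

### 2.3 Fast queries yield a predictor for the keys

**Lemma 6.** For each $\mu$ there is a function $g_\mu:[U]\to[1/K,K]$, determined by $(C_\mu,F_\mu)$ and with average value $1$, such that

$$\sum_\mu\sum_{t\in\mu}\mathbb E\log g_\mu(X_t)\ \ge\ N\big(\gamma k-\log(q+2)\big).$$

*Proof.* Define

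$$p_\mu(x)=\Pr[x\in\mathrm{Yes}_\nu\mid P_\mu,\Lambda_\nu],\qquad \tilde p_\mu(x)=\Pr[x\in\mathrm{Yes}_\nu\mid C_\mu,\Lambda_\nu],$$

$$\phi_\mu(x)=\max\Big\{\mathbf 1[x\in\mathrm{Hit}_\mu],\ \big(\tilde p_\mu(x)-p_\mu(x)\big)^2\Big\}\in[0,1].$$

By Lemma 5, $(C_\mu,F_\mu)$ determines $\phi_\mu$.

*The score of a fixed key is small.* Let $\mu_1,\dots,\mu_K$ be the level-$a$ intervals of $\nu$, in order. The pair $(P_{\mu_{j+1}},\Lambda_\nu)$ determines $C_{\mu_j}$, which in turn determines $P_{\mu_j}$. Hence

$$p_{\mu_1}(x),\ \tilde p_{\mu_1}(x),\ p_{\mu_2}(x),\ \tilde p_{\mu_2}(x),\ \dots$$

is a martingale in $[0,1]$. Its expected squared increments sum to at most $1$. Also, each cell probed by the query places $x$ in at most one set $\mathrm{Hit}_\mu$. So, for every $x$ and $\nu$,

$$\sum_{\mu\subset\nu}\mathbb E\,\phi_\mu(x)\le q+1.\tag{4}$$

*The score of an inserted key is large.* Let $t\in\mu$. Since $\Lambda_\nu$ is a function of $(C_\mu,F_\mu)$, the variables $X_\mu$ and $F_\mu$ remain independent given $(C_\mu,\Lambda_\nu)$. Under this conditioning, $X_t$ is therefore independent of $\mathrm{Yes}_\nu\setminus\mathrm{Hit}_\mu$. It follows that

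$$\Pr[X_t\in\mathrm{Yes}_\nu\setminus\mathrm{Hit}_\mu]\le\mathbb E\,\tilde p_\mu(X_t).$$

Correctness of queries now gives

$$\Pr[X_t\in\mathrm{Hit}_\mu]+\mathbb E\,\tilde p_\mu(X_t)\ge\tfrac23.\tag{5}$$

For a fresh uniform key $X^*$, we have

$$\mathbb E\,p_\mu(X^*)=\Pr[X^*\in\mathrm{Yes}_\nu]\le\tfrac14+\tfrac34\cdot\tfrac13=\tfrac12.$$

By Pinsker's inequality,

$$\mathbb E\,p_\mu(X_t)\le\tfrac12+\sqrt{I(X_t;P_\mu,\Lambda_\nu)}.$$

Since $X_t$ is independent of its past, the information under the root is at most $I(X_t;\Lambda_\nu\mid P_{\{t\}})$. By the chain rule, these quantities sum over $t\in\nu$ to at most $H(\Lambda_\nu)\le2\,\mathbb E\,r_\nu+1$. Their average over all $N$ times is thus at most $2t_u+2^{-a}\le1/144$. By concavity, the average of $\mathbb E\,p_\mu(X_t)$ is at most $7/12$.

Pointwise, $\mathbf 1[x\in\mathrm{Hit}_\mu]+\tilde p_\mu(x)-p_\mu(x)\le2\sqrt{\phi_\mu(x)}$. With (5), this shows that the average of $\mathbb E\sqrt{\phi_\mu(X_t)}$ is at least $1/24$. Hence

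$$\sum_\mu\sum_{t\in\mu}\mathbb E\,\phi_\mu(X_t)\ge\gamma N.\tag{6}$$

*Normalization.* Put

$$Z_\mu=\frac1U\sum_xK^{\phi_\mu(x)}\in[1,K],\qquad g_\mu(x)=K^{\phi_\mu(x)}/Z_\mu.$$

Convexity gives $K^\phi\le1+K\phi$ for $\phi\in[0,1]$. By (4), the average of $\mathbb E Z_\mu$ over $\mu$ is at most $q+2$. The average of $\mathbb E\log Z_\mu$ is therefore at most $\log(q+2)$. Since $\log g_\mu=k\phi_\mu-\log Z_\mu$, the lemma follows from (6). ∎

### 2.4 Information is written late or early

Let $V_\mu=(A_\mu,Y_\mu,F_\mu)$. Let $J_\beta$ be the interval from the start of $\beta$ to the end of $\mu$, and let $T_\beta$ be the multiset of keys inserted in $J_\beta$. Define

$$\mathrm{late}_\beta=I(X_\beta;V_\mu\mid P_\beta,Y_\beta),\qquad \mathrm{early}_\beta=I(S_\beta;Y_\beta\mid P_\beta,T_\beta).$$

We use the Donsker–Varadhan inequality in the following form. Suppose that the law of $S'$ given $(Z,\Gamma)$ equals the law of $S$ given $\Gamma$. Then $I(S;Z\mid\Gamma)$ is the relative entropy of the law of $(S,Z,\Gamma)$ with respect to that of $(S',Z,\Gamma)$. So for positive $\psi$,

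$$I(S;Z\mid\Gamma)\ \ge\ \mathbb E\log\psi(S,Z,\Gamma)-\log\mathbb E\,\psi(S',Z,\Gamma).\tag{7}$$

**Lemma 7.** $\displaystyle\sum_\beta(\mathrm{late}_\beta+\mathrm{early}_\beta)\ge N\big(\gamma k-\log(q+2)-2-t_u\big)$.

*Proof.* Fix $\beta$, and write $|J_\beta|=j|\beta|$, where $1\le j\le K$. For a multiset $s$, put $g^\otimes(s)=\prod_{x\in s}g(x)$, counting multiplicities. Define

$$f_{p,y}(s)=\mathbb E\big[g_\mu^\otimes(s)\mid P_\beta=p,\ Y_\beta=y\big].$$

If $y$ is impossible given $p$, set $f_{p,y}\equiv1$. In all cases $f_{p,y}$ is a mixture of functions $g^\otimes$, where each $g$ has average $1$ and maximum at most $K$.

*First application of (7).* Take $S=S_\beta$, $Z=g_\mu$, $\Gamma=(P_\beta,Y_\beta)$ and $\psi=g_\mu^\otimes(S)/f_\Gamma(S)$. By the definition of $f$, we have $\mathbb E\,\psi(S',Z,\Gamma)=1$. Since $g_\mu$ is a function of $(P_\beta,V_\mu)$, data processing gives

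$$\mathrm{late}_\beta\ \ge\ \sum_{t\in\beta}\mathbb E\log g_\mu(X_t)-\mathbb E\log f_{P_\beta,Y_\beta}(S_\beta).\tag{8}$$

*Second application of (7).* Take $S=S_\beta$, $Z=Y_\beta$, $\Gamma=(P_\beta,T_\beta)$ and $\psi=2^{-r_\beta}f_{P_\beta,Y_\beta}(S)$. This is permitted because $Y_\beta$ determines $r_\beta$.

Choose a uniformly random set $Q\subseteq J_\beta$ of $|\beta|$ times, independently of everything else. Let $S'$ be the multiset of keys inserted at those times. Given the whole run, the law of $S'$ depends only on $T_\beta$. By exchangeability, it equals the law of $S_\beta$ given $(P_\beta,T_\beta)$, as (7) requires.

Condition on $(P_\beta,X_\beta,Q)$. Then $Y_\beta$ lies in a fixed set $\mathcal L$ of at most $2^{r_\beta}$ values, so

$$\psi(S',Z,\Gamma)\le2^{-r_\beta}\sum_{y\in\mathcal L}f_{P_\beta,y}(S').$$

Under this conditioning, the keys at times in $Q\setminus\beta$ are still independent and uniform. Each term $f_{P_\beta,y}(S')$ therefore has conditional expectation at most $K^{|Q\cap\beta|}$.

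Every $D\subseteq\beta$ satisfies $\Pr[D\subseteq Q]\le j^{-|D|}$. Hence

$$\mathbb E\,\psi(S',Z,\Gamma)\le\mathbb E\,K^{|Q\cap\beta|}\le\sum_{D\subseteq\beta}K^{|D|}\Pr[D\subseteq Q]\le(1+K/j)^{|\beta|}.$$

Now (7) yields

$$\mathrm{early}_\beta\ \ge\ \mathbb E\log f_{P_\beta,Y_\beta}(S_\beta)-\mathbb E\,r_\beta-|\beta|\log(1+K/j).\tag{9}$$

Add (8) and (9), so that the terms involving $f$ cancel, and sum over $\beta$. Within each $\mu$, the index $j$ takes each value from $1$ to $K$ once, and

$$\sum_{j=1}^K\log(1+K/j)=\log\binom{2K}{K}\le2K.$$

The last terms of (9) therefore total at most $2N$. The terms $\mathbb E\,r_\beta$ total at most $Nt_u$. Lemma 6 completes the proof. ∎

### 2.5 Proof of Proposition 4

Lemma 5 gives $I(X_\mu;F_\mu\mid C_\mu)=0$. Also, $Y_\beta$ is a function of $V_\mu$. The chain rule and (2) give

$$\begin{aligned}
H(Y_\mu\mid P_\mu)+H(A_\mu)&\ge I(X_\mu;A_\mu,Y_\mu\mid P_\mu)=I(X_\mu;V_\mu\mid P_\mu)\\
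&=\sum_{\beta\subset\mu}I(X_\beta;V_\mu\mid P_\beta)\\
&=\sum_{\beta\subset\mu}\big[I(X_\beta;Y_\beta\mid P_\beta)+\mathrm{late}_\beta\big]\\
&\ge\sum_{\beta\subset\mu}\big[H(Y_\beta\mid P_\beta)-\mathbb E\,r_\beta+\mathrm{late}_\beta\big].
\end{aligned}\tag{10}$$

For the second part of the potential, note that $S_\mu$ and $T_\beta$ determine each other given $P_\beta$. Also, $X_\beta$ is independent of $T_\beta$ given $(P_\beta,S_\beta)$, so

$$I(X_\beta;Y_\beta\mid P_\beta,T_\beta,S_\beta)=I(X_\beta;Y_\beta,T_\beta\mid P_\beta,S_\beta)\ge I(X_\beta;Y_\beta\mid P_\beta,S_\beta).$$

Using these facts, the chain rule and (2), we get

$$\begin{aligned}
H(Y_\mu\mid P_\mu,S_\mu)&\ge I(X_\mu;Y_\mu\mid P_\mu,S_\mu)\\
&\ge\sum_{\beta\subset\mu}I(X_\beta;Y_\beta\mid P_\beta,T_\beta)\\
&=\sum_{\beta\subset\mu}\big[\mathrm{early}_\beta+I(X_\beta;Y_\beta\mid P_\beta,T_\beta,S_\beta)\big]\\
&\ge\sum_{\beta\subset\mu}\big[\mathrm{early}_\beta+H(Y_\beta\mid P_\beta,S_\beta)-\mathbb E\,r_\beta\big].
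\end{aligned}\tag{11}$$

Adding (10) and (11) and summing over $\mu$ gives

$$\Phi(W,a)-\Phi(W,a-k)\ge\sum_\beta(\mathrm{late}_\beta+\mathrm{early}_\beta)-2Nt_u-\sum_\mu H(A_\mu).$$

The proposition follows from Lemma 7 and (3). ∎

### 2.6 Proof of Theorem 2

By choosing $c_2$ large, we may assume that $N$ is large. We may also assume $t_u\le\min\{\gamma,B^{-1/2}\}$, since otherwise $t_u=\Omega(\log B/B)$ and we are done. Put

$$a_0=\lceil(1-\delta/2)\log N\rceil,\qquad L=\log N-a_0=\Omega(\log N),$$

$$k_0=\Big\lceil\tfrac2\gamma\big(\log(q+2)+24+(w+4)t_u\big)\Big\rceil,\qquad h=\lfloor\log(L/k_0)\rfloor.$$

Then $2^{a_0}\ge\max\{Mw,288\}$. Since $k_0=O(\log q+B^{-1/2}\log N)$,

$$h\ge\tfrac12\log\min\Big\{B,\frac{\log N}{\log q}\Big\}-O(1).$$

It therefore suffices to show that $t_u=\Omega(h/B)$ when $h\ge1$.

Halve the window $(a_0,a_0+2^hk_0]$ recursively, ending with $2^h$ leaf windows of length $k_0$. For a window $W$, let $\Psi(W)$ be its potential at its left endpoint.

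Consider $W=(a-k,a+k]$, with halves $W_1=(a-k,a]$ and $W_2=(a,a+k]$. The lists $Y^{W_1}_\beta$ and $Y^{W_2}_\beta$ together determine $Y^W_\beta$. Apply subadditivity of entropy, and then Proposition 4 to $W_2$. Since $k\ge k_0$,

$$\Psi(W)\le\Phi(W_1,a-k)+\Phi(W_2,a-k)\le\Psi(W_1)+\Psi(W_2)-\gamma kN/2.$$

On each of the $h$ layers of the recursion, the values of $k$ sum to $2^{h-1}k_0$. The potential of the root window is nonnegative. Therefore

$$\sum_{W\text{ leaf}}\Psi(W)\ \ge\ \gamma h\,2^hk_0N/4.\tag{12}$$

On the other hand, $Y^W_\mu$ has a prefix code using one bit per insertion, two bits per probe, and $b$ further bits per marked probe. Each probe is marked by at most one leaf window. Thus

$$\sum_{W\text{ leaf}}\Psi(W)\le2\big(2^h(N+2Nt_u)+bNt_u\big)\le6\cdot2^hN+2bNt_u.\tag{13}$$

Since $\gamma k_0\ge48$, the term $6\cdot2^hN$ is at most half of the right side of (12). Using $2^hk_0\ge L/2$, we conclude that

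$$t_u\ge\frac{\gamma hL}{32Bw}=\Omega(h/B).\qquad∎$$

## 3. The upper bound

The construction uses the recursive halving of fingerprints from [IP12], and the merge schedule and check characters from [CFS18]. We make two changes. First, we separate the branching factor from the cost of maintaining routing tables, which gives part (b). Second, we reduce each merge of compressed fingerprints to integer sorting with only constant-factor expansion. Iacono and Pătraşcu observed that linear-time sorting would speed up their structure. The reduction here has to work even when a fingerprint is much shorter than $\log B$ bits.

For $\varepsilon>0$ we use the following result, with its model conventions.

**Sorting theorem** ([LLL26], Theorem 3.1 and its extension in the appendix). Fix $0<\varepsilon'<1/2$. Suppose words have $\Theta(\log N')$ bits, blocks have $B'$ words, and the cache has $M'$ words, where $2B'\le M'\le N'$. Then $N'$ one-word integers can be sorted deterministically, using polynomial disk space, in

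$$O\!\left(\frac{N'}{B'}\Big(1+\frac{\log N'}{(\log(M'/B'))^{1-\varepsilon'}(\log M')^{\varepsilon'}}\Big)\right)\text{ I/Os}.$$

### 3.1 The structure

Round $B$ down to a power of two. Fix an integer $2\le k\le\log N$, and put $K=2^k$. Let $d$ be the least power of two with $dk\ge\log N$, and put $m=dB$. Then $d\le\log N$ and $mk=\Theta(Bw)$.

Every update is appended to a log, with deletions recorded as tombstones. For $0\le i\le d$, a *level-$i$ node* is an aligned interval of $n_i=mK^i$ log positions. The nodes form a $K$-ary tree.

A node is *complete* once all its positions are filled. The $d+1$ nodes containing the next free position are *open*. The root is always open because $n_d>N$.

We use a $t$-wise independent hash function, where $t=\Theta(\log N)$ has a sufficiently large constant. It maps a key to

$$(h_0,h_1,\dots,h_d),\qquad h_0\in[m],\qquad h_j=(\rho_j,\chi_j)\in[K]\times[16K^2].$$

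We call $\rho_j$ a *routing digit* and $\chi_j$ a *check digit*. A hash value has $O(\log N)$ bits. A random polynomial over a binary field represents the function in $O(\log N)=O(B)$ words, which we keep in cache.

**Tiles.** Let $v$ be a complete level-$i$ node. Let $e\le d$ be a power of two dividing $i$; when $i=0$, all such powers qualify. Split $[m]$ into $e$ equal consecutive slices.

The array $D_e(v)$ has one *tile* for each $(\pi,s)\in[K]^i\times[e]$. This tile is the set

$$\big\{(h_0,h_{i+1},\dots,h_{i+e})(x)\ :\ x\text{ is updated in }v,\ (\rho_1,\dots,\rho_i)(x)=\pi,\ h_0(x)\in\text{slice }s\big\}.$$

Thus $D_e(v)$ has $e|v|/m$ tiles. The expected number of distinct keys contributing to a tile is at most $m/e$.

**Leaf tables.** A complete leaf also has $d$ buckets, one for each of $d$ equal slices of $[m]$. A bucket stores the leaf's latest update for each key whose $h_0$ lies in that slice.

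**Routing tables (part (a) only).** Here we assume $kK=O(B)$. For each $i$ with $n_i\le N$, let $K_i$ be the least power of two that is at least $\min\{K,N/n_i\}$. Each level-$(i+1)$ node has a table with slots indexed by $[K]^i\times[K_i]$.

When its $j$th child $v$ completes, we process each record $(h_0,h_{i+1})$ of each tile $(\pi,0)$ of $D_1(v)$. We add the triple $(j,h_0,h_{i+1})$ to slot $(\pi,\rho_{i+1}\bmod K_i)$.

### 3.2 Every tile, bucket and slot fits in $O(1)$ blocks

**Loads.** Let $\xi$ be a sum of $t$-wise independent $[0,1]$-valued variables with $\mathbb E\xi\le\theta$. The moment argument of [SSS95] gives

$$\Pr[\xi\ge2\theta+t]\le2^{-t}.\tag{14}$$

Indeed, consider the sum of products over ordered $t$-tuples of distinct variables. Its expectation is at most $\theta^t$, and it is at least $(2\theta)^t$ on the event in (14).

Since $m/e\ge B=\Omega(t)$, (14) bounds the load of a tile by $O(m/e)$ and the load of a leaf bucket by $O(B)$. A key contributes at most $K$ triples to a slot, and the expected total contribution is at most $m$. Dividing contributions by $K$ and applying (14) bounds the load of a slot by $2m+Kt=O(m)$.

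There are polynomially many tiles, buckets and slots. All these bounds therefore hold simultaneously with probability at least $1-N^{-c}$.

If a capacity is ever exceeded, we maintain only the log from then on and answer queries by scanning it. This preserves correctness and the update bounds, and adds $O(1)$ to the expected query time.

**Encoding.** We store a set by Elias-coding the gaps between its sorted elements. For any $G\ge1$, a gap $\Delta$ costs at most

$$1+2\log\Delta\le1+2\log G+2\Delta/G$$

bits. Taking $G=2^{O(\ell)}$ gives the following fact for $\ell\ge1$.

> **(∗)** Suppose a collection of sets has $O(m')$ elements in total, and their universes have total size $m'2^{O(\ell)}$. Then their total code length is $O(m'\ell)$ bits.

For a tile, take $m'=m/e$ and $\ell=ek$. For a slot, take $m'=m$ and $\ell=k$. In both cases the size is $O(mk)=O(Bw)$ bits.

We allocate a fixed number of blocks to each tile, bucket and slot, so all addresses are computable. Unions and projections of coded sets need only $O(B)$ words of workspace, since the output can be generated in order by repeated scans in cache.

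### 3.3 Updates

Nodes that complete at the same time are processed from the bottom up.

**Leaves.** When a leaf $v$ completes, stably radix-sort its updates by slice, using $\log d$ binary passes. One further scan produces its leaf table and $D_d(v)$. The cost is $O((1+\log d)/B)$ per update.

**Truncation.** Given $D_{2e}(v)$, we obtain $D_e(v)$ by uniting tiles of adjacent slices and dropping the last $e$ fields. This costs $O(1)$ I/Os per tile.

**Regrouping.** Suppose a node $u$ of level $j\ge1$ completes. Let $e$ be the largest power of two dividing $j$, and put $i=j-e$. Then $2e$ divides $i$ and $2e\le d$. So $D_{2e}(v)$ has already been built for every level-$i$ node $v\subset u$. We build $D_e(u)$ from these arrays, and obtain the other arrays of $u$ by truncation.

**Lemma 8.** There is a constant $\eta=\eta(\varepsilon)>0$ such that regrouping costs $O\big(1+(e/d)^\eta\sigma_\varepsilon\big)$ I/Os per tile of $D_e(u)$.

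*Proof.* Put $\ell=ek$ and $m'=m/e$. Note that $\log m'=\Theta(\log B)$. We treat each $(\pi,s)\in[K]^i\times[e]$ separately.

The *sources* are the $2^\ell$ level-$i$ nodes $v\subset u$. Each supplies tiles $(\pi,2s)$ and $(\pi,2s+1)$ of $D_{2e}(v)$. The *destinations* are the $2^\ell$ tiles $(\pi\pi',s)$ of $D_e(u)$, where $\pi'\in[K]^e$.

A source record is sent to $\pi'=(\rho_{i+1},\dots,\rho_{i+e})$, and is shortened to $(h_0,h_{i+e+1},\dots,h_{i+2e})$. Call the set sent from one source to one destination a *message*. Each destination tile is exactly the union of its incoming messages.

*Forming packets.* By (∗), the messages of one source have total code length $O(m'\ell)$. Cut each nonempty message into pieces of $\ell+\log m'$ bits, padding the last piece. Prefix each piece with its destination, source, sequence number and length. The resulting *packets* have $w'=\Theta(\ell+\log B)$ bits.

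A source has $O(\min\{2^\ell,m'\})$ nonempty messages, and

$$\min\{2^\ell,m'\}\cdot(\ell+\log m')=O(m'\ell).$$

This is clear if $\ell\ge\frac12\log m'$. Otherwise the left side is $O(\sqrt{m'}\log m')$. Hence, even with headers and padding, the packets of a source occupy $O(m'\ell)=O(Bw)$ bits.

All packets can therefore be written in $O(2^\ell)$ I/Os. Once they are ordered by destination, source and sequence number, another $O(2^\ell)$ I/Os produce the destination tiles.

*Ordering the packets.* Write $\kappa_\alpha=(\log(M/B))^{1-\alpha}(\log M)^\alpha$. We have two methods.

The first is a stable radix sort on the $\ell$-bit destination, with $\Theta(\min\{M/B,2^\ell\})$ buckets per pass. It costs $O(2^\ell(1+\ell/\kappa_0))$ I/Os. Since $\ell/\log N=\Theta(e/d)$, this proves the lemma for $\varepsilon=0$, with $\eta=1$.

For $\varepsilon>0$, fix $\varepsilon'\in(\varepsilon,1/2)$. The second method applies the sorting theorem with word size $w'$ and

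$$B'=\lfloor Bw/w'\rfloor,\qquad M'=\lfloor M/(2B)\rfloor B',\qquad N'=\Theta(2^\ell B'),$$

padding the input as needed. If $N'<M'$, we sort in cache instead. We have $B'=\Omega(B)$ and $B'=O(B^2)$, so $w'=\Theta(\log N')$, as the theorem requires. Also $M'=\Omega(M)$, $M'/B'=\Theta(M/B)$ and $\log N'=O(\log N)$. The cost is thus $O(2^\ell(1+\log N/\kappa_{\varepsilon'}))$.

Use the cheaper method, and put $\eta=1-\varepsilon/\varepsilon'$. Since $\kappa_0^\eta\kappa_{\varepsilon'}^{1-\eta}=\kappa_\varepsilon$,

$$\min\Big\{\frac\ell{\kappa_0},\frac{\log N}{\kappa_{\varepsilon'}}\Big\}\le\Big(\frac\ell{\kappa_0}\Big)^{\eta}\Big(\frac{\log N}{\kappa_{\varepsilon'}}\Big)^{1-\eta}=\Big(\frac{\ell}{\log N}\Big)^\eta\sigma_\varepsilon.\qquad∎$$

**Total cost.** For a fixed $e$, arrays $D_e$ occur on at most $d/e$ levels. Each such level produces at most $e/m$ tiles per update. This is at most $1/B$ tiles per update in all. Summing over $e=1,2,4,\dots,d$, and including the log and the leaves, gives amortized cost

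$$O\!\left(\frac{1+\log d+\sigma_\varepsilon}{B}\right).\tag{15}$$

Routing tables, when used, cost $O(K)$ I/Os per tile of $D_1$. They add $O(K/B)$ per update.

**Space.** The log, leaf tables, arrays $D_1$ and routing tables occupy $O(N/B)$ blocks.

An array $D_{2e}(v)$ at level $i$ can be discarded once the level-$(i+e)$ ancestor of $v$ has been processed. For each relevant $i$ with $n_i\le N$, we therefore reserve $O(e\min\{N,n_{i+e}\}/m)$ reusable blocks. For fixed $e$, the level $i$ ranges over multiples of $2e$. At most one such $i$ has $n_i\le N<n_{i+e}$, and the other reservations form a geometric series. They total $O(eN/m)$ blocks, which sums over $e$ to $O(N/B)$.

### 3.4 Queries

A complete level-$i$ node $v$ *accepts* $x$ if some key updated in $v$ agrees with $x$ on

$$h_0,\ \rho_1,\dots,\rho_{i+1},\ \chi_{i+1}.$$

One tile of $D_1(v)$ decides this. We can therefore find all accepting children of a node in $O(K)$ I/Os. With routing tables, one slot suffices, and the cost is $O(1)$.

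A query for $x$ performs a depth-first search from the root. It visits open and accepting children, from newest to oldest. At the open leaf it scans that part of the log, in $O(d)$ I/Os. At a complete leaf it reads one bucket of the leaf table. It stops at the first leaf containing an update to $x$ and answers according to the latest such update. If there is no such leaf, it reports that $x$ is absent.

Every complete node containing $x$ accepts $x$, so the answer is always correct.

Let $\mathcal P$ consist of the open nodes and the nodes containing the latest update to $x$, if there is one. This set does not depend on the hash function, and $|\mathcal P|\le2d+2$. By the search order, every visited node outside $\mathcal P$ is complete and does not contain $x$. It remains to count these *false visits*.

**Lemma 9.** Let $\mathcal Z$ be a fixed set of $z<t$ complete nodes, none containing $x$. Suppose any two nodes of $\mathcal Z$ that share a key are nested. Then all nodes of $\mathcal Z$ accept $x$ with probability at most $(8K^2)^{-z}$.

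*Proof.* If all the nodes accept, choose a witness key for each, and group the nodes by witness. This partitions $\mathcal Z$ into chains with distinct witnesses.

Consider a chain $Q$ with lowest level $i$ and highest level $i+g$. There are at most $n_i$ choices for its witness. Each choice succeeds with probability $(16K^2)^{-|Q|}/n_{i+g+1}$, because different levels use different check digits. Given the hash of $x$, distinct witnesses succeed independently. The probability in the lemma is thus at most

$$(16K^2)^{-z}\sum_{\text{partitions}}\ \prod_QK^{-g(Q)-1}.$$

The chains of a partition have distinct lowest nodes. At most $2^g$ chains have a given lowest node and a given value of $g$. Since $K\ge4$, the sum over partitions is at most

$$\Big(1+\sum_{g\ge0}2^gK^{-g-1}\Big)^z\le2^z.\qquad∎$$

**Expectation.** A false visit at distance $j$ from $\mathcal P$ requires a chain of $j$ nodes to accept falsely. There are at most $|\mathcal P|K^j$ such chains. Lemma 9 applies to a chain for every update sequence. The expected number of false visits is therefore at most

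$$|\mathcal P|\sum_{j\ge1}(8K)^{-j}=O(d).$$

**High probability.** If the updated keys are distinct, any two nodes sharing a key are nested. Put $z=(c+4)d$, so that $|\mathcal P|\le z<t$.

The first $z$ false visits, together with $\mathcal P$, form a rooted subtree. Such a subtree is specified by $K$ bits per node, in breadth-first order, indicating which children are false visits. The number of possibilities is at most

$$\binom{K(|\mathcal P|+z)}{z}\le(6K)^z.$$

By Lemma 9, the probability of $z$ or more false visits is at most $K^{-z}\le N^{-c}$.

A query therefore costs $O(d)$ I/Os with routing tables and $O(Kd)$ without them, in both senses stated in Theorem 1.

### 3.5 Proof of Theorem 1

For (a), use routing tables and take $k=\max\{2,\lfloor\frac12\log\lambda\rfloor\}$. Then $K=O(\lambda)$, $kK=O(B)$ and $d=O(\log_\lambda N)$. Moreover,

$$\log d\le\log\log N=\log\log M+\log\log_MN\le\log\log M+\sigma_\varepsilon.$$

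Adding the routing-table cost to (15) gives the claimed update bound.

For (b), omit the routing tables and take $k=\max\{2,\lfloor\log(q/\log N)\rfloor\}$. Then $Kd=O(q)$. If $q\ge\log^2N$, then $d=O(\log N/\log q)$. Otherwise $\log\frac{2\log N}{\log q}=\Omega(\log\log N)$. In either case

$$1+\log d=O\Big(\log\frac{2\log N}{\log q}\Big),$$

and (15) gives the claimed update bound. ∎

## 4. What remains open

For $\log N\le q\le N$ and the parameters of Corollary 3, the upper and lower bounds on $Bt_u$ agree up to constant factors and the additive sorting term $\sigma_\varepsilon$. This paper does not settle the Iacono–Pătraşcu conjecture when $\log_MN=\omega(\log\log N)$. As they point out, proving that case would imply a superlinear lower bound for external-memory sorting.
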